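# Energy bounds and relevant perturbations of unitary rational conformal field theories

Claude

*Autonomous unpublished manuscript*

**Abstract.** A.B. Zamolodchikov proposed to define two-dimensional quantum field theories by adding relevant fields to a conformal field theory. Rigorous constructions have concerned particular models, chiefly sine-Gordon and Ising. In this paper we treat every unitary rational conformal field theory and the whole relevant range $0<\Delta<2$. We construct unitary, causal, Poincaré covariant local scattering operators for all couplings. As a consequence, each perturbation has a Haag–Kastler net on Minkowski space with a Poincaré invariant vacuum of positive energy, whose short distance limit is the conformal theory.

## Introduction

Let $\Phi_a$ be finitely many scalar primary fields of a 2d conformal field theory (CFT), with dimensions $0<\Delta_a<2$. The formal Hamiltonian
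$$H+\sum_a\lambda_a\int\Phi_a(0,y)\,dy$$
is expected to define a relativistic quantum field theory [Zam87, Zam89]. There are two difficulties. The number of counterterms grows without bound as $\Delta_a\to2$, and in infinite volume there is no small parameter.

Most rigorous results use a Gaussian measure or a lattice model. The Euclidean sine-Gordon model, where $\Delta=\beta^2/4\pi$, was studied in infinite volume for $\beta^2\le4\pi$ [FP77, BW24], and in finite volume for $\beta^2<8\pi$ [DH00]. For the Ising model in a magnetic field see [CGN16], and for finite volume expansions around minimal models see [CF94]. In real time, Bahns, Fredenhagen and Rejzner constructed the sine-Gordon net for $\beta^2<4\pi$ and left its vacuum representation open [BFR21]. Jäkel and Tanimoto proposed a programme for general CFTs on de Sitter space, and took its first steps for free boson fields with $\Delta<1/2$ [JT23].

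Our goal is to solve both problems on Minkowski space for all unitary rational CFTs. Theorem 4.4 constructs Bogoliubov's operators $S(g)$ for all real test functions $g$, with renormalized conformal perturbation theory as their asymptotic expansion. Theorem 5.4 constructs the vacuum for every constant coupling $\lambda$.

#### Compression principle

Wassermann, Toledano-Laredo and Gui bound an intertwining operator by realizing it as a compression of a field with simple commutation relations [Was98, TL04, Gui18]. We use this principle in the tensor product form of [TL04], where it is applied to Heisenberg algebras. Here we tensor an arbitrary chiral field with a Heisenberg intertwining operator, so that the total weight is $3/2$. The product satisfies an anticommutation relation involving only fields of weight at most $2$. This bounds the compression by the Minkowski Hamiltonian, and all later estimates start from that bound.

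#### From energy bounds to dynamics

We renormalize a finite number of orders by Speer's analytic method [Spe69], and use them to define a cutoff Hamiltonian at each length scale. Neighbouring scales are related by local unitaries, in the spirit of [Gli68, GW93, Vid07]. The error is tiny on states of low energy, but only relatively bounded on the others. The main step (proposition 4.3) shows that these two estimates together survive a change of scale. It uses the method of [CTW22] for localizing an energy bound.

The net is then obtained as in [BF00], and box Hamiltonians as in [FL14]. To get a Lorentz invariant vacuum we show that the pressure on the walls is minus the energy density. The ground state therefore minimizes the energy density in every frame.

#### Examples

The results apply to all relevant scalar perturbations of the diagonal unitary minimal models. These include the $\Phi_{1,3}$ flows, whose dimensions tend to $2$, the Ising model with both temperature and magnetic field, and the tricritical Ising model. They also apply to WZW and coset models, and to the sine-Gordon model for every rational $\beta^2/8\pi\in(0,1)$.

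#### Outline of this paper

Chapter 1 fixes the setting. Chapter 2 proves the energy bounds, and chapter 3 constructs the perturbation series. Chapter 4 solves the ultraviolet problem and chapter 5 the infrared problem. Remaining questions are listed in chapter 6.

## 1 Background

### 1.1 Intertwining operators

Inner products are antilinear in the first variable. Our vertex operator algebras (VOAs) are unitary, strongly rational and completely unitary. The last condition means that all modules are unitarizable and that the forms on intertwining operators defined in [Gui19b] are positive. It was proved for the standard families in [Gui18, Gui19b, Ten24], and in general in the preprint [OAI26]. Modules are finite sums of irreducible unitary modules. We fix an integer $q$ such that all conformal weights lie in $q^{-1}\mathbb Z$.

Let $W$ be irreducible with lowest weight $h$, let $a\in W(h)$, and let $\mathcal Y$ be an intertwining operator with charge space $W$. With $z(u)=(1+iu)/(1-iu)$, we call
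$$\phi(u)=(-iz'(u))^h\,\mathcal Y(a,z(u))$$
a **chiral field of weight $h$**. We use the following facts; see [Hua05], [Gui19a, chapter 2] and [Gui19b].

**(I1)** Matrix elements of $\phi_1(u_1)\cdots\phi_n(u_n)$ converge for $|z(u_1)|>\dots>|z(u_n)|$. They continue analytically along all paths of distinct points in the strip $|\mathrm{Im}\,u|<1$. Continuation along a braid gives a finite sum of products of chiral fields of the same weights, in permuted order. These fields depend only on the braid. The $q$-th power of a full twist of neighbouring points acts trivially.

**(I2)** As $\zeta\downarrow0$, the matrix elements of $\zeta^{\sum h_j}\phi_1(\zeta u_1)\cdots\phi_n(\zeta u_n)$ converge to those of a module homomorphism. Indeed, by associativity the limit is the operator attached to a vector of weight zero.

**(I3)** Let $\|a\|=1$, and let $\bar a\in\overline W$ be the conjugate vector. Normalize the intertwining operator of type $\binom{V}{\overline W\,W}$ so that
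$$\beta(x):=x^{2h}\mathcal Y(\bar a,x)a=\Omega+xb_1+x^2b_2+\cdots,\qquad b_j\in V(j).$$
For each module $M$ there is an intertwining operator $\mathcal L$ of type $\binom{W\boxtimes M}{W\,M}$, through which all those with charge space $W$ and source space $M$ factor by module maps. For $m\in M$ and $|z|<1<|w|$,
$$\langle\mathcal L(a,1/\bar w)m,\mathcal L(a,z)m\rangle=(1-z/w)^{-2h}K(w,z),\tag{1.1}$$
where $K(w,z)=\langle m,Y_M(\beta(w-z),z)m\rangle$ near $w=z$. This is complete unitarity. Since $K$ has no monodromy around the diagonal, it is holomorphic on $(\mathbb C\setminus(-\infty,0])^2$.

### 1.2 The stress tensor

Let $T(k)$ be the stress tensor smeared with $k\in\mathbb R+C_c^\infty(\mathbb R)$. Thus $P=T(1)\ge0$ generates translations of $u$. By [FH05],
$$T(\chi^2)+c_\chi\ge0,\qquad c_\chi=\frac c{12\pi}\int\chi'^2,\tag{1.2}$$
and the analogous inequality holds on the circle. An increasing diffeomorphism $\sigma$ of $\mathbb R$ which is a dilation outside a compact set is implemented by a unitary $U(\sigma)$, and
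$$U(\sigma)^*PU(\sigma)=T(\chi^2)+c_\chi,\qquad\chi^2=1/\sigma'.\tag{1.3}$$
Energy-bounded chiral fields transform as primary fields under these maps and under translations, by the proof of [CKLW18, proposition 6.4].

### 1.3 Full conformal field theories

Points of Minkowski space are $p=(t,y)$, and $u=t-y$, $v=t+y$. Let $\mathcal F$ be a module of $V\otimes V'$ containing $V\otimes V'$ once. Let $\mathcal H$ be its completion and $\Omega$ its vacuum. The two VOAs act in $u$ and $v$, and $H=P_L+P_R$.

We fix finitely many fields $\Phi_a(p)$ on $\mathcal F$. Each is a finite sum of products $\phi(u)\otimes\phi'(v)$ of chiral fields of weight $\Delta_a/2\in(0,1)$. We assume that they are hermitian and commute at spacelike separation. After shrinking $\mathcal F$, no proper submodule containing $\Omega$ is invariant under them. The relevant scalar primaries of any unitary full field algebra [HK07] over $V\otimes V'$ are of this form. The diagonal model is an example [Gui19b, section 8.3].

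Let $\mathcal H^m$ be the Sobolev spaces with norms $\|\psi\|_m=\|(1+H)^m\psi\|$. An operator has **order $d$** if it maps $\mathcal H^{m+d}$ boundedly to $\mathcal H^m$ for all real $m$. If $X$ and its iterated commutators with $H$ map $\mathcal H^d$ to $\mathcal H^{-d}$, then $X$ has order $2d$. Applying (1.2) to $\chi^2=2\|k\|_\infty\pm k$, we see that $T(k)$ has order $1$. By (1.3), $U(\sigma)$ has order $0$.

A diamond is a product of a $u$-interval and a $v$-interval, and $O_r=\{|u|,|v|<r\}$. An operator or form is **weakly localized** in a diamond if it commutes with every $U(\sigma)$, in either variable, with $\sigma$ trivial on the corresponding interval. We write $\tau_p$ for translations, and $\tau_y=\tau_{(0,y)}$.

Fix an even smooth $\chi$ with values in $[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For $r\ge1$ put $\chi_r=\chi(\cdot/r)$ and
$$\mathsf e_r=T_L(\chi_r^2)+T_R(\chi_r^2)+\mathrm{const}\ \ge0,$$
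where the constant is the sum of the two constants in (1.2). It is $O(1/r)$. The following lemma adapts the method of [CTW22].

**Lemma 1.1.** *Let $X$ be weakly localized in $O_r$.*

*(a) If $\pm X\le a+bH$, then $\pm X\le a+b\,\mathsf e_r$.*

*(b) If $d\in\mathbb N$ and $\|X\psi\|\le C\|\psi\|_d$, then $\|X\psi\|\le C\|(1+\mathsf e_r)^d\psi\|$.*

*Moreover,*
$$\int_0^R\tau_y(\mathsf e_r)\,dy\le C(rH+1+R/r).\tag{1.4}$$

*Proof.* By dilation we may take $r=1$. Let $\beta$ be an even bump supported in $2<|u|<3$, with values in $[0,1]$ and equal to $1$ on an interval. For $0<\delta<1$ put $\chi^\delta=\chi+\delta(1-\chi-s\beta)$. The integral $\int((\chi^\delta)^{-2}-\delta^{-2})$ is negative at $s=0$ and tends to $+\infty$ as $s\to1$. Choose $s$ so that it vanishes.

Then $\sigma(u)=\int_0^u(\chi^\delta)^{-2}$ is the identity on $[-1,1]$ and a dilation near infinity. Conjugating by $U(\sigma)$ in both variables fixes $X$. By (1.3) it turns $H$ into an operator which tends to $\mathsf e_1$, as an operator of order $1$, when $\delta\to0$. This proves (a) and (b).

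The function $k(u)=\int_0^R\chi(u+y)^2dy$ is bounded by a constant $m$, and $\int k'^2\le C$. Applying (1.2) to $2m-k$ gives (1.4). ∎

## 2 Compression principle

### 2.1 Fields of weight one and two

**Lemma 2.1.** *Let $b\in V$ be quasi-primary of weight $d\in\{1,2\}$, and let $b(u)$ be its field on the line, acting on a module. Then $(1+P)^{-3}b(u)(1+P)^{-3}$ is bounded.*

*Proof.* We may assume that the modes satisfy $b_n^*=b_{-n}$. Let $E\ge1$ be an integer and $\psi$ a unit vector with $L_0\le E$. We claim that the trigonometric polynomial $p_b(\vartheta)=\sum_n\langle\psi,b_n\psi\rangle e^{-in\vartheta}$ satisfies $|p_b|\le CE^d$.

For $d=1$ this follows from Cauchy–Schwarz and Sugawara's inequality $\frac12b_0^2+\sum_{n>0}b_{-n}b_n\le\|b\|^2L_0$.

For $d=2$, the vector $b^2:=b_{(1)}b$ is again hermitian and quasi-primary, and
$$[b_m,b_n]=\tfrac{m-n}2(b^2)_{m+n}+\tfrac{\|b\|^2}6(m^3-m)\delta_{m,-n}.$$
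Put $B=\sum_{E<n\le3E}b_{-n}$. Since $B^*\psi=0$, we have $\langle\psi,[B^*,B]\psi\rangle\ge0$. Together with its rotations this says
$$\tilde p_{b^2}\ge-C\|b\|^2E^2,$$
where the tilde denotes the Fejér mean of order $2E$.

The map $b\mapsto b^2$ has derivative $4\cdot\mathrm{id}$ at the conformal vector $\nu$. Hence, given $b$, both $2\nu\pm\eta b$ are squares for some $\eta>0$. It follows that $\eta|\tilde p_b|\le2\tilde p_\nu+CE^2$. The circle version of (1.2), applied to $4E$ minus the Fejér kernel, gives $\tilde p_\nu\le CE^2$. Finally $\sup|p_b|\le2\sup|\tilde p_b|$ by the Bernstein–Szegő inequality. This proves the claim.

Summing over dyadic energy ranges, we get for $0<s\le1$
$$|\langle\psi',b(0)\psi\rangle|\le Cs^{-d}\|(1+sL_0)^3\psi'\|\,\|(1+sL_0)^3\psi\|.$$
Conjugation by the dilation by $s$ removes $s^{-d}$. It turns $sL_0$ into $\frac12(P+s^2P^\circ)$, where $P^\circ$ generates special conformal transformations. Let $s\to0$ and translate. ∎

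### 2.2 Main result

**Theorem 2.2.** *Every chiral field of weight $h\le3/2$ satisfies polynomial energy bounds with respect to $P$. For real $u$ and $s>0$,*
$$\|e^{-sP}\phi(u)e^{-sP}\|\le Cs^{-h}.$$

*Proof.* It suffices to treat $\mathcal L$. Let $\mathcal E(z)$ be the Heisenberg intertwining operator with charge $\alpha$, $(\alpha|\alpha)=3-2h$, applied to the vacuum. Then
$$\langle\mathcal E(1/\bar w),\mathcal E(z)\rangle=(1-z/w)^{2h-3},$$
and the component of $\mathcal E(z)$ along the lowest weight vector is $1$. Thus $\mathcal L(a,z)m$ is a compression of $\mathcal L(a,z)m\otimes\mathcal E(z)$.

Let $\overline{\mathcal L}$ be the operator of (I3) for $\overline W$. By skew-symmetry, its series $\beta$ is $e^{xL_{-1}}\beta(-x)$. So (1.1) holds for $\overline{\mathcal L}$ with the arguments of $K$ exchanged. For $f\in C_c^\infty(-\pi,\pi)$ and $z=re^{i\vartheta}$, $r<1$, put
$$\xi=\int f(\vartheta)\,\mathcal L(a,z)m\otimes\mathcal E(z)\,d\vartheta,\qquad\xi'=\int\overline{f(\vartheta)}\,z^3\,\overline{\mathcal L}(\bar a,z)m\otimes\mathcal E(z)\,d\vartheta .$$
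With $x=z/w$, the kernels which multiply $K$ in $\|\xi\|^2$ and $\|\xi'\|^2$ are
$$(1-x)^{-3}=\sum_{k\ge0}\binom{k+2}2x^k,\qquad x^{-3}(1-x^{-1})^{-3}=\sum_{k\le-3}\binom{k+2}2x^k.$$
Therefore
$$\lim_{r\uparrow1}\big(\|\xi\|^2+\|\xi'\|^2\big)=\sum_{k\in\mathbb Z}\binom{k+2}2\iint e^{ik(\vartheta-\vartheta')}f(\vartheta)\overline{f(\vartheta')}K(e^{i\vartheta'},e^{i\vartheta})\,d\vartheta\,d\vartheta'.$$
The sum over $k$ is a second order differential operator applied to $\delta(\vartheta-\vartheta')$. So only the coefficients $\Omega,b_1,b_2$ of $\beta$ contribute. By lemma 2.1,
$$\|\phi(f)m\|\le C\|f\|_{C^2}\|(1+P)^4m\|$$
for $f$ supported in $[-1,1]$.

Write $\delta=f_0+f_1^{(4)}$ with $f_0,f_1\in C_c^2(-1,1)$, and use $\phi(f')=-i[P,\phi(f)]$. This bounds $(1+P)^{-8}\phi(0)(1+P)^{-8}$. Translation and dilation covariance finish the proof. ∎

**Corollary 2.3.** *For chiral fields of weight at most $3/2$, the function*
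$$G(u)=e^{-P}\phi_1(u_1)\cdots\phi_n(u_n)e^{-P}$$
*is a multivalued holomorphic function, with values in the bounded operators, of distinct points with $|\mathrm{Im}\,u_j|<1/2$. It obeys the braid relations (I1). If the mutual distances are at least $d$, where $d\le1$, then $\|G(u)\|\le Cd^{-\sum h_j}$ on all sheets reached by braids of bounded length.*

*Proof.* For $\mathrm{Im}\,u_1<\dots<\mathrm{Im}\,u_n$, theorem 2.2 defines $G$. It gives the stated bound with the distances between imaginary parts in place of $d$.

The map $u\mapsto(u+i)/2$ fixes $z=0$. So $e^{-P}$ is a dilation composed with a linear bijection of the finite energy vectors. Matrix elements of $G$ between such vectors are therefore rescaled correlation functions, both having products of smeared fields as boundary values. By (I1) they continue, and the preceding bound holds wherever the imaginary parts are distinct.

At a general point, restrict to the disc $u+cd\,\zeta(1,2,\dots,n)$, $|\zeta|\le1$, with $c$ small. The logarithm of the modulus of a matrix element is subharmonic, and $\int_0^{2\pi}\log|a+\sin\vartheta|\,d\vartheta$ is bounded below uniformly in $a\in\mathbb R$. This gives the bound at the centre. ∎

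## 3 The renormalized perturbation series

### 3.1 Analytic regularization

Test functions have one component for each field, and we suppress the index. Put $\Phi(f)=\sum_a\int f_a\Phi_a$. Dilations act by
$$(\delta_\ell f)_a(p)=\ell^{\Delta_a-2}f_a(p/\ell).$$
We write $f\succ k$ if $\operatorname{supp}f$ does not meet the causal past of $\operatorname{supp}k$.

Put $w(p)=\log(iu+0)+\log(iv+0)$, which is real and even for spacelike $p$. For complex parameters $s_{ij}=s_{ji}$ and points with distinct $u$'s and distinct $v$'s, define
$$T^s(p_1,\dots,p_n)=\Phi(p_1)\cdots\Phi(p_n)\prod_{i<j}e^{s_{ij}w(p_i-p_j)}\qquad(u_1>\dots>u_n),$$
and extend by symmetry. By locality, any ordering compatible with the causal order gives the same result. By corollary 2.3, $e^{-H}T^se^{-H}$ is continuous in the points when all $\mathrm{Re}\,s_{ij}$ are large.

**Lemma 3.1.** *The function $s\mapsto e^{-H}T^se^{-H}$ continues meromorphically as a tempered distribution with values in $B(\mathcal H)$. Its poles lie on hyperplanes.*

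*Proof.* Fix an ordering of the $u_j$ and one of the $v_j$. Our function is then a finite sum of products $G(u)\otimes G'(v)$, times powers of the differences.

Use the gaps between neighbouring $u_j$ as coordinates, and treat gaps $\ge1$ as parameters. Divide the remaining region into Hepp sectors, in which the small gaps are, in decreasing order, $x_1,\ x_1x_2,\ x_1x_2x_3,\dots$ with $0<x_i\le1$. Each $u_i-u_j$ is a monomial in $x$ times a function without zeros on the closed cube.

A loop around $x_i=0$ is a product of full twists of disjoint groups of points. By (I1), corollary 2.3 and the removable singularity theorem, a fixed monomial times $G$ is holomorphic in the $x_i^{1/q}$ near each point of the cube. The bounds are uniform in the parameters.

Do the same for $v$. What remains are integrals of smooth functions of the $x_i^{1/q}$ against $\prod x_i^{l_i(s)}$, with $l_i$ affine. Integration by parts continues them. ∎

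By construction,
$$U(\delta_\ell)^*T^s(\delta_\ell f)U(\delta_\ell)=\ell^{2\sum_{i<j}s_{ij}}\,T^s(f).\tag{3.1}$$
Hence $\|e^{-\ell H}T^s(f)e^{-\ell H}\|$ grows polynomially in $1/\ell$, with an exponent independent of $f$. Commutators with $H$ act on $f$. So $T^s(f)$ has a finite order independent of $f$, locally uniformly in $s$ away from the poles.

We say that an operator of finite order is **localized** in a diamond $O$ if it lies in the following bicommutant, taken among operators of finite order: that of the $\Phi(f)$, $e^{iT_L(k)}$, $e^{iT_R(k)}$ with test functions supported in $O$ or its sides. Such operators are weakly localized, and they commute when their diamonds are spacelike.

If $\operatorname{supp}f\subset O^n$, then $T^s(f)$ is localized in $O$. For large $\mathrm{Re}\,s$ it is a limit of sums of products of smeared fields, and commutation relations continue analytically.

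### 3.2 Main result

Following [Spe69], let $T_n$ be the iterated constant term of $T^s$ at $s=0$, averaged over all orderings of the variables $s_{ij}$. This operation is multiplicative on functions of disjoint sets of variables. It sets to zero any variables on which no pole depends, and it commutes with $F(s)\mapsto F(\bar s)^*$.

Let $I\sqcup J=\{1,\dots,n\}$, and consider
$$T^s(p_I)\,T^s(p_J)\prod_{i\in I,\,j\in J}e^{s_{ij}w(p_i-p_j)}.\tag{3.2}$$
Translate $p_J$ by a complex time $z$ with $\mathrm{Im}\,z>0$. The operator product remains a distribution of bounded order, holomorphic in $z$. The scalar factor becomes smooth, with derivatives growing polynomially in $1/\mathrm{Im}\,z$. Since $z$-derivatives can be moved to the test function, the boundary value at $z=0$ exists. It is entire in the $s_{ij}$ with $i\in I$, $j\in J$. So the constant term of (3.2) is $T_{|I|}T_{|J|}$.

For large $\mathrm{Re}\,s$, the function $T^s$ equals (3.2) wherever no $p_i$, $i\in I$, lies in the causal past of a $p_j$, $j\in J$. Hence $T_n=T_{|I|}T_{|J|}$ there.

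Now replace $T^s(p_I)$ in (3.2) by $(-1)^{|I|}T^{\bar s}(p_I)^*$ and sum over $I$. The sum vanishes, because moving the point with the largest $u$ between $I$ and $J$ changes only the sign. Taking constant terms gives unitarity.

We have verified the axioms of [EG73]. Their standard consequences [EG73, BF00], together with (3.1), give the following.

**Theorem 3.2.** *The formal series $S(g)=\sum_n\frac{(-i)^n}{n!}T_n(g^{\otimes n})$, with $T_1=\Phi$, is unitary for real $g$ and Poincaré covariant. It satisfies*
$$S(g+f+k)=S(g+f)S(g)^{-1}S(g+k)\qquad(f\succ k).\tag{3.3}$$
*Its terms are localized and of finite order. Moreover, $U(\delta_\ell)^*T_n(\delta_\ell\,\cdot)U(\delta_\ell)$ is a polynomial in $\log\ell$ whose coefficients are distributions of the same kind.*

From now on couplings are real. The advanced and retarded fields are
$$\Phi^g_{\rm adv}(f)=i\,\partial_sS(g+sf)|_{s=0}\,S(g)^{-1},\qquad\Phi^g_{\rm ret}(f)=S(g)^{-1}\Phi^g_{\rm adv}(f)S(g).\tag{3.4}$$
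By (3.3), both $\Phi^g_{\rm adv}(f)$ and $S(g+f)S(g)^{-1}$ depend only on $g$ near the causal future of $\operatorname{supp}f$. Likewise $\Phi^g_{\rm ret}(f)$ and $S_g(f):=S(g)^{-1}S(g+f)$ depend only on $g$ near its causal past.

## 4 Local scattering operators

### 4.1 Regularization at one scale

Fix $0<\kappa<2-\max\Delta_a$ and an integer $N\ge4/\kappa$. We consider families of couplings $g$, with numbers $\ell,\epsilon\in(0,1]$ which may vary with $g$. We say that $g$ has **size $\epsilon$ at scale $\ell$** if, for every $j$, the functions
$$\epsilon^{-1}(1+|\log\ell|)^j\,\delta_\ell^{-1}g$$
and each of their derivatives are bounded uniformly over the family. Then $g$ has size $\eta^\kappa\epsilon$ at scale $\eta\ell$, uniformly in $\eta\le1$. A bounded family in $C_b^\infty$ has size $\ell^\kappa$ at scale $\ell$.

Constants are uniform over the family. If $g$ depends on a parameter and its derivative has the same size, the estimates of sections 4.1 and 4.2 also hold for the first derivative, by the product rule.

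At scale $\ell$, norms are defined with $\ell H$ in place of $H$. We write $X=O_d(a)$ if the norm of $X:\mathcal H^{m+d}\to\mathcal H^m$ is at most $C_ma$ for every $m$. We write $X\equiv Y$ if $X-Y=O_d(\epsilon^N)$ for some $d$ depending only on $N$. A formal series $X$ in $g$ is identified with its truncation $X^{<N}$ below degree $N$. This identification respects products modulo $\equiv$.

A **local series** is a formal series in $g$ without constant term, built from the $T_n$, which is localized in a diamond of radius $r\ell$ and depends only on $g$ there. We call $r$ its range. By theorem 3.2, its term of degree $n$ is $O_d(\epsilon^n)$. The same is true of the iterated commutators of this term with $\ell H$, with the same $d=d(n)$.

**Lemma 4.1.** *To each hermitian local series $X$ one can assign a hermitian operator $\hat X$, of at most three times the range, with $\hat X=O_0(\epsilon^{1/2})$ and $\hat X\equiv X$.*

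*Proof.* Rescale to $\ell=1$ and centre the diamond. Let $d\in\mathbb N$ bound the orders in $X^{<N}$, and put $\delta=1/2d$. Choose a real $F(x)=\int\varphi(t)e^{itx}dt$, with $\varphi\in C_c^\infty$, such that $F-1$ vanishes at $0$ to order $d'\ge N/\delta$. Put
$$F_\epsilon=F(\epsilon^\delta\mathsf e_r),\qquad\hat X=F_\epsilon X^{<N}F_\epsilon.$$

The operators $e^{it\mathsf e_r}$ are $O_0(1)$ for bounded $t$. Hence $\mathsf e_r^jF_\epsilon=O_0(\epsilon^{-\delta j})$, and Taylor's formula gives $F_\epsilon-1=O_{d'}(\epsilon^N)$. So $\hat X\equiv X$.

For $m\in\mathbb N$, commute $H^m$ through $X^{<N}$ and apply lemma 1.1(b) to each iterated commutator. Commutators with $\mathsf e_r$ do not raise the order of a power of $H$. Thus
$$\|X^{<N}F_\epsilon\psi\|_m\le C\epsilon\sum_{j\le d}\|\mathsf e_r^jF_\epsilon\psi\|_m\le C\epsilon^{1/2}\|\psi\|_m.$$
Duality and interpolation give the estimate for $\hat X$ for all $m$. ∎

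For a formal unitary $e^{iX}$, the unitary $e^{i\hat X}$ is $1+O_0(\epsilon^{1/2})$. By Taylor's formula to order $2N$, it is $\equiv e^{iX}$.

A **density** at scale $\ell$ is a sequence of hermitian operators $X_j(g)$, $j\in\mathbb Z$, vanishing for $g=0$. We require that $X_j$ be localized in a diamond of radius $r\ell$ about $(0,j\ell)$, and depend only on $g$ there. Its **sum** is $\ell^{-1}\sum_jX_j$. All ranges $r$ below are bounded by an absolute constant. The density is **negligible** if
$$X_j=O_1(\epsilon^{1/2})\quad\text{and}\quad X_j\equiv0.$$

**Lemma 4.2.** *Let $X_j=O_1(\epsilon^{1/2})$ be a density. Suppose that $X_j\equiv X_j^{\rm f}$, where the $X_j^{\rm f}$ are local series whose sum vanishes for all compactly supported $g$. Then the sum of $X_j$ is the sum of a negligible density.*

*Proof.* Take $\ell=1$. Let $\eta_{a,b}(y)$ be a cutoff equal to $1$ on $[a,b]$, with edges of unit width, and put
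$$J_j=\sum_{i\ge j}X_i^{\rm f}(\eta_{a,b}\,g)=-\sum_{i<j}X_i^{\rm f}(\eta_{a,b}\,g).$$
The first expression is independent of $a\le j-r$, and the second is independent of $b\ge j+r$. So $J_j$ is a local series, and $J_j-J_{j+1}=X_j^{\rm f}$. The density $X_j-\hat J_j+\hat J_{j+1}$ has the required properties. ∎

### 4.2 Change of scale

Fix a smooth nondecreasing $\theta$, equal to $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. Fix an even bump $\rho$ supported in $[-1,1]$, of integral $1$. Put $\theta_\ell(p)=\theta(-t/\ell)$ and
$$\varphi(g;0)=\Phi_{\rm adv}^{\theta_\ell g}\big(\ell^{-2}\theta'(-t/\ell)\rho(y/\ell)\,g\big).$$
Then $\ell^2\varphi$ is a local series. Let $\hat\varphi$ be obtained from lemma 4.1, and define $\varphi(g;p)$ and $\hat\varphi(g;p)$ by translation covariance. Put
$$\mathsf V_\ell(g)=\int\varphi(g;(0,y))\,dy,\qquad\hat{\mathsf V}_\ell(g)=\int\hat\varphi(g;(0,y))\,dy,\qquad g^t=\tau_{(-t,0)}g.$$
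The formal series $S(\theta_\ell g^t)e^{-itH}$ solves the Schrödinger equation with Hamiltonian $H+\mathsf V_\ell(g^t)$.

Let $L$ be a large integer, to be fixed below. The formal series $D(g)=S(\theta_{\ell/L}g)S(\theta_\ell g)^{-1}$ therefore satisfies
$$D^*(H+\mathsf V_{\ell/L})D-iD^*\dot D=H+\mathsf V_\ell,\tag{4.1}$$
where the dot is the derivative of $D(g^t)$.

Cut $(\theta_{\ell/L}-\theta_\ell)g$ into pieces of width $O(\ell)$, and add them to $\theta_\ell g$ in a bounded number of layers. Keep the pieces of each layer far apart. This writes $D$ as a product of gates $S(G+k)S(G)^{-1}$. Since $G$ vanishes for $t>0$, each gate is the exponential of a local series. Replace each gate $e^{iX}$ by $e^{i\hat X}$, and call the product $\hat D$.

Expanding layer by layer, we see that
$$\hat D^*(H+\hat{\mathsf V}_{\ell/L})\hat D-i\hat D^*\dot{\hat D}-(H+\hat{\mathsf V}_\ell)\tag{4.2}$$
is the sum of a density which is $O_1(\epsilon^{1/2})$. By (4.1) and lemma 4.2, it is the sum of a negligible density.

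Now let $g$ have size $\epsilon$ at a top scale $\ell\in L^{-\mathbb N}$. Put $\ell_k=L^{-k}\ell$ and $\epsilon_k=L^{-k\kappa}\epsilon$. Let $\hat D_k$ be the circuit at scale $\ell_k$, and $\mathcal D_k=\hat D_{k-1}\cdots\hat D_0$. Choose $m_0$ so that negligible densities are $O_{m_0}(\epsilon^N)$. For a density put
$$\alpha=\sup_j\|X_j\|_{\mathcal H^{m_0}\to\mathcal H},\qquad\beta=\sup_j\|X_j\|_{\mathcal H^{1/2}\to\mathcal H^{-1/2}}.$$
When there is a parameter, the suprema include the first derivative.

**Proposition 4.3.** *Let $L$ be large enough, and then $\epsilon$ small enough. If $X$ is the sum of a negligible density at scale $\ell_k$, then $\mathcal D_k^*X\mathcal D_k$ is the sum of a density at scale $\ell$ with*
$$\alpha\le C2^{-k}\epsilon^N,\qquad\beta\le C2^{-k}\epsilon^{1/2}.$$

*Proof.* Consider a density with norms $\alpha,\beta$ at some scale, which we normalize to $1$. Grouping $L$ consecutive terms gives a density $Y=L\sum X_j$ at scale $L$, where the Hamiltonian is $H'=LH$. Since $H\le H'$,
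$$\|Y(1+H')^{-m_0}\|\le L^2\alpha.\tag{4.3}$$
By lemma 1.1(a), $\pm X_j\le\beta(1+\tau_y\mathsf e_{r+1})$ for all $y\in[j,j+1]$. So (1.4) gives
$$\pm Y\le C\beta(L^2+H'),\tag{4.4}$$
with $C$ independent of $L$.

Split a vector $\psi=\psi_0+\psi_1$ at $H'=L^2$. Use (4.4) for $\langle\psi_1,Y\psi_1\rangle$, and (4.3) for the three terms containing $\psi_0$. We get
$$\pm Y\le2C\beta H'+3L^2(1+L^2)^{m_0}\alpha.$$

Next conjugate by the circuit at the larger scale. Only boundedly many gates act on $Y$. For small $\epsilon$, each is within distance $1$ of the identity on $\mathcal H^{m_0}$ and $\mathcal H^{\pm1/2}$. The new range is at most $r/L$ plus an absolute constant, so ranges stay bounded. The new norms satisfy
$$\alpha'\le C_0L^2\alpha,\qquad\beta'\le C_0\beta+C_1\alpha.$$
Here $C_0$ is independent of $L$ and $N$, while $C_1$ need not be.

Choose $L$ with $\min(L,L^{\kappa/2})\ge2C_0$. Initially $\alpha\le CL^{-4k}\epsilon^N$ and $\beta\le CL^{-k\kappa/2}\epsilon^{1/2}$. Iterating $k$ times gives the claim. ∎

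### 4.3 Main result

Let $S_k(g)$ be the scattering operator of the Hamiltonian $H+\hat{\mathsf V}_{\ell_k}(g^t)$. It is a bounded perturbation of $H$, and
$$S_k(g)=T\exp\Big(-i\int dt\int dy\,\hat\varphi(g;(t,y))\Big).$$

#### Removing the cutoff

Multiply the propagator by $\mathcal D_k(g^t)^*$. The result $\tilde U_k(t)$, normalized to be $e^{-itH}$ at early times, has the Hamiltonian
$$\tilde H_k=H+\hat{\mathsf V}_\ell+\sum_{j<k}\mathcal D_j^*X^{(j)}\mathcal D_j,$$
where $X^{(j)}$ is (4.2) at scale $\ell_j$. At late times $\mathcal D_k=1$, so $S_k(g)=e^{itH}\tilde U_k(t)$.

By proposition 4.3 and lemma 1.1, $\tilde H_k(g)$ converges to a form $\tilde H(g)$ in the norm of maps $\mathcal H^{1/2}\to\mathcal H^{-1/2}$. So do its first derivatives. If $g$ is supported in a spatial interval of length $R\ge\ell$, then
$$\pm(\tilde H_k-H)\le C\epsilon^{1/2}(H+\ell^{-2}R),\tag{4.5}$$
and the same bound holds for parameter derivatives. For small $\ell$, the form $\tilde H(g)$ depends only on $g$ in $|t|\le1$.

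Thus $\mathsf N_k(t)=\tilde H_k(g^t)+\ell^{-2}R$ is comparable with $H+\ell^{-2}R$. We use this in two situations. In the first, $g$ is in a bounded subset of $C_c^\infty$, and $\pm\dot{\mathsf N}_k\le C\mathsf N_k$ during a time $O(1)$. In the second, $g$ is supported in $O_{r\ell}$, and $\pm\dot{\mathsf N}_k\le C\ell^{-1}\mathsf N_k$ during a time $O(\ell)$. In both cases Gronwall's lemma gives
$$\tilde U_k^*(H+\ell^{-2}R)\tilde U_k\le C(H+\ell^{-2}R),\tag{4.6}$$
with $C$ independent of $k$ and $\ell$. The same holds for the inverse.

By Duhamel's formula, $\tilde U_k$ is Cauchy as a map $\mathcal H^{1/2}\to\mathcal H^{-1/2}$. By (4.6) and interpolation, it converges strongly on $\mathcal H$ to a unitary $\tilde U$ (cf. [Kis64]).

The convergence is also strong on $\mathcal H^{1/2}$. Indeed, $\mathsf N_k\tilde U_k\psi$ solves the same equation on $\mathcal H^{-1/2}$, with the bounded perturbation $i\dot{\mathsf N}_k\mathsf N_k^{-1}$. This perturbation converges in norm, so the Dyson series converges strongly. The same argument gives strong continuity in $g$.

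We may now define $S(g)=\lim_kS_k(g)$. From here on, $S$ and (3.4) refer to these operators. Passing to the limit in Duhamel's formula gives
$$\Phi^g_{\rm ret}(f)=\int\tilde U(t)^*\,d\tilde H(g^t)[f^t]\,\tilde U(t)\,dt.\tag{4.7}$$

The limit does not depend on the choice of $\epsilon$ or $N$. Two choices change $\hat{\mathsf V}_{\ell_k}$ by the sum of a negligible density, hence $\tilde H_k$ by $O(2^{-k})$.

#### Covariance

Each $S_k$ is covariant under translations. For boosts $\Lambda_s$, put
$$\hat\varphi_s(p)=U(\Lambda_s)^*\hat\varphi(\Lambda_sg;\Lambda_sp)U(\Lambda_s),$$
$$a=\int\hat\varphi_s(\Lambda_{-s}(t,y))\,dy,\qquad b=-\int y\,\hat\varphi_s(\Lambda_{-s}(t,y))\,dy.$$
Let $Z(s,t)$ solve $i\partial_tZ=aZ$ with $Z=1$ at early times. At late times $Z$ equals $\Sigma_k(s):=U(\Lambda_s)^*S_k(\Lambda_sg)U(\Lambda_s)$, and
$$\partial_s\Sigma_k=-i\Sigma_k\int Z^*\mathcal CZ\,dt,\qquad\mathcal C=\partial_sa-\partial_tb-i[a,b].$$

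It is enough to compute $\mathcal C$ at $s=t=0$ for every $g$. Writing $\hat\varphi_y=\hat\varphi(g;(0,y))$, and taking $\partial_s$ at a fixed point, we find
$$\mathcal C=\int(\partial_s\hat\varphi_s)(0,y)\,dy+\frac i2\iint(y'-y)[\hat\varphi_y,\hat\varphi_{y'}]\,dy\,dy'.$$
The first integrand involves only the boost about the point $(0,y)$. On an operator localized near that point, this boost acts through $T_L(k)+T_R(k')$ with $k,k'$ supported at scale $\ell_k$. In the second integrand only $|y-y'|=O(\ell_k)$ contributes. So $\mathcal C$ is the sum of a density at scale $\ell_k$ which is $O_1(\epsilon_k^{1/2})$.

Its formal counterpart vanishes. Indeed, since $\rho$ is even, the formal $a$ and $b$ are the logarithmic derivatives in $t$ and $s$ of one formal series: $S$ evaluated at $g$ times $\theta((t-(\Lambda_sp)^0)/\ell_k)$.

By lemma 4.2 and proposition 4.3, $\mathcal D_k^*\mathcal C\mathcal D_k$ is $O(2^{-k})$ as a form on $\mathcal H^{1/2}$. By (4.6), $\partial_s\Sigma_k\to0$ weakly, locally uniformly in $s$. So $S$ is Poincaré covariant.

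#### Causality

If $\operatorname{supp}f$ is later in time than $\operatorname{supp}k$, then (3.3) holds exactly at all small cutoffs, hence in the limit. By covariance it holds whenever a spacelike line separates the supports in this order.

For general $f\succ k$, cut $f$ and $k$ into pieces so small that each pair is separated by such a line. Relation (3.3) says that $S_{g+f}(k)=S_g(k)$. Now $S_g(\sum k_j)$ is a product of factors $S_{g'}(k_j)$, and none of them changes when a piece of $f$ is added to $g'$. So (3.3) holds in general.

#### Asymptotics

Suppose that $g$ is supported in $O_{r\ell}$. By proposition 4.3, $\tilde H-H-\hat{\mathsf V}_\ell$ has norm $O(\ell^{-1}\epsilon^N)$ from $\mathcal H^{m_0}$ to $\mathcal H$. The propagator at the top scale is $O_0(1)$. By Duhamel's formula, $S(g)-S_0(g)$ has norm $O(\epsilon^N)$ between the same spaces. The Dyson series of $S_0(g)$ is $\equiv$ the formal series.

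The form bounds below follow from (4.5)–(4.7); for (b) take $\epsilon=\ell^\kappa$ small. We summarize the results of this chapter.

**Theorem 4.4.** *There are unitaries $S(g)$, for real test functions $g$, with $S(0)=1$ and the following properties.*

*(a) $S$ is Poincaré covariant and satisfies (3.3). Each $S(g)$ is weakly localized in every diamond containing $\operatorname{supp}g$.*

*(b) $S(g)^{\pm1}$ is bounded on $\mathcal H^{\pm1/2}$, and strongly $C^1$ in $g$ as a map $\mathcal H^{1/2}\to\mathcal H^{-1/2}$. For $f,g$ in a bounded subset of $C_c^\infty$ and $\eta>0$, both forms (3.4) lie between $\pm(\eta H+C_\eta)$.*

*(c) Let $f,g$ have small size $\epsilon$ at scale $\ell$, and support in $O_{r\ell}$. Then both forms (3.4) lie between $\pm C\epsilon^{1/2}(1+\ell H)$. For every $N$ there is $m$ such that*
$$\|(S(g)-S^{<N}(g))\psi\|\le C\epsilon^N\|(1+\ell H)^m\psi\|,$$
*where $S^{<N}$ is the truncated series of theorem 3.2.*

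## 5 The vacuum

### 5.1 The interacting net

Fix a constant coupling $\lambda$. For a diamond $O$, choose $g$ equal to $\lambda$ near $\overline O$, and consider the operators $S_g(f)$ with $\operatorname{supp}f\subset O$.

For another choice $g'$, write $g'-g=k_++k_-$ with $k_+\succ f\succ k_-$ for all such $f$. By (3.3),
$$S_{g'}(f)=S_g(k_-)^*S_g(f)S_g(k_-).$$
So these operators generate a von Neumann algebra $\mathcal M(O)$ independent of $g$, with generators $S_\lambda(f)$ and representations $A\mapsto A^g$. This is the algebraic adiabatic limit of [BF00]. The net $\mathcal M$ is local and Poincaré covariant. Let $\mathfrak A$ be the $*$-algebra generated by the $S_\lambda(f)$.

Let $P_n$ generate translations along a future unit timelike vector $n$. Differentiating the covariance of $S$ gives
$$S(g)^*P_nS(g)=P_n+\Phi^g_{\rm ret}(\partial_ng).$$
Split $\partial_ng=w_-+w_+$, and put
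$$Q=P_n+\Phi^g_{\rm ret}(w_-)=S(g)^*\big(P_n-\Phi^g_{\rm adv}(w_+)\big)S(g).$$
If $w_+\succ f\succ w_-$, then (3.3) gives $S_g(f)^*QS_g(f)=Q+\Phi_{\rm ret}^{g+f}(\partial_nf)$. In our applications $Q$ is a closed semibounded form on $\mathcal H^{1/2}$. Integrating,
$$e^{isQ}S_g(f)e^{-isQ}=S_g(\tau_{sn}f)\tag{5.1}$$
as long as the translates of $f$ stay between $w_-$ and $w_+$.

### 5.2 Ground states in a box

Put $b=\lambda\,\theta(t)\theta(y)\theta(R-y)$, cut off at a time much later than all those considered. The box Hamiltonian is
$$H_R=H+\Phi^b_{\rm ret}\big(\lambda\,\theta'(t)\theta(y)\theta(R-y)\big).$$
Cut the test function into unit pieces, and use theorem 4.4(b) and lemma 1.1. This gives
$$\pm(H_R-H)\le\tfrac12H+CR.\tag{5.2}$$
So $E(R)=\inf\operatorname{spec}H_R$ is $O(R)$. Put $\mu=\liminf_{R\to\infty}E(R)/R$.

**Lemma 5.1.** *There are a sequence $R\to\infty$ and unit vectors $\psi_R\in\mathcal H^{1/2}$, with expectations $\langle\cdot\rangle$, such that:*

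*(i) $\langle H_R\rangle=\mu R+o(R)$;*

*(ii) $\|(e^{-itH_R}-e^{-itE(R)})\psi_R\|\to0$ uniformly for $|t|\le4R$;*

*(iii) if $f=\lambda\,\theta(t-3)\theta(T-t)k(y)$, where $k(y)$ is $\theta'(y)$ or $\theta'(R-y)$ and $5\le T\le4R$, then $\langle\Phi^b_{\rm ret}(f)\rangle=\mu T+o(R)$.*

*Proof.* All boxes form a bounded family in $C_b^\infty$, so one top scale serves for all of them. For $t\ge2$, the form $\tilde H(b^t)=:\tilde H_R$ is independent of $t$. By (4.7),
$$H_R=\tilde U(2)^*\tilde H_R\tilde U(2).$$
Since $\tilde H$ is $C^1$ in norm, $E$ is continuous.

Put $F(R)=E(R)-\mu R$. There are $R_0\to\infty$ and $\eta\to0$ with $F(R_0)\le\eta R_0$ and $F\ge-\eta R_0$ on $[R_0/2,3R_0/2]$. On this interval, $F(R)+5\eta|R-R_0|$ has its minimum at an interior point $R$. There $F(R)=o(R)$, and for small $x$,
$$E(R+x)\ge E(R)+\mu x-5\eta|x|.$$

Take a unit vector $\tilde\psi$ in the spectral subspace $[E(R),E(R)+\delta]$ of $\tilde H_R$. Move either wall outwards by $x$, and use $\tilde\psi$ as a trial vector. This gives
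$$E(R+x)\le E(R)+\delta+x\langle\tilde\psi,d\tilde H[\lambda k]\tilde\psi\rangle+o(x),$$
uniformly in $\tilde\psi$. Choose $x$ small, of both signs, and then $\delta$ small. The expectation on the right is then within $6\eta$ of $\mu$.

Put $\psi_R=\tilde U(2)^*\tilde\psi$. Properties (i) and (ii) hold for small $\delta$. In (4.7) we may replace $e^{-it\tilde H_R}\tilde\psi$ by a phase times $\tilde\psi$, with an error that vanishes as $\delta\to0$ for fixed $R$. Integrating $f^t$ over $t$ then gives (iii). ∎

Along an ultrafilter, define a state on $\bigcup_O\mathcal M(O)$ by
$$\omega(A)=\lim_R\frac1R\int_{\sqrt R}^{R-\sqrt R}\big\langle(\tau_{(2R,y)}A)^b\big\rangle\,dy.\tag{5.3}$$
By (5.1) and (ii), the time $2R$ may be replaced by any continuous function of $y$ with values in $[R/2,7R/2]$. In particular $\omega$ is translation invariant.

### 5.3 Tilted slices

Fix a rapidity $s$, and let $n=(\cosh s,\sinh s)$. Use the coordinates
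$$t'=(t-2R)\cosh s-y\sinh s,\qquad y'=y\cosh s-(t-2R)\sinh s.$$
The line $t'=0$ crosses the box in a segment of length $R'=R/\cosh s$. For small $\ell$, switch off the interaction along this segment:
$$g=b\,(1-\theta(t'/\ell)),\qquad w=\lambda\,\ell^{-1}\theta'(t'/\ell)\,\theta(y'-4)\,\theta(R'-4-y').$$
Put
$$Q=S(g)^*\big(P_n+\Phi^g_{\rm adv}(w)\big)S(g)=P_n+\Phi^g_{\rm ret}(\partial_ng+w),$$
and let $\mathcal E=\langle S(g)^*P_nS(g)\rangle$ be the final energy.

Cut $w$ into pieces of width $\ell$. Theorem 4.4(c) and lemma 1.1, used in the tilted frame, give
$$\pm\Phi^g_{\rm adv}(w)\le C\ell^{\kappa/2}(P_n+\ell^{-2}R'),\tag{5.4}$$
with $C$ independent of $s$ and $\ell$. We take $\ell$ so small that $C\ell^{\kappa/2}\le1/2$.

**Lemma 5.2.** *For fixed $s$ and $\ell$,*
$$\inf\operatorname{spec}Q\ge\mu R'-o(R),\qquad\langle Q\rangle=\mu R'+o(R).$$
*Consequently $\mathcal E\le C\ell^{\kappa/2-2}R'+o(R)$, with $C$ independent of $s$ and $\ell$.*

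*Proof.* Call $f$ a corner term if it is supported within bounded distance of one of the four corners of $\operatorname{supp}g$, with derivatives bounded uniformly in $R$. Fix $\eta>0$. By theorem 4.4(b), the field $\Phi^g_{\rm ret}(f)$ of a lower corner term is bounded by $\eta H+C_\eta$. That of an upper corner term is bounded by $\eta S(g)^*P_nS(g)+C_\eta$.

Near the causal future of $\operatorname{supp}w$ we have $g=\lambda(1-\theta(t'/\ell))$. By covariance, the spectrum of $Q$ therefore depends only on $R'$ and $\ell$. For $s=0$, $Q$ differs from $H_R$ by upper corner terms. Together with (5.4), this proves the first assertion.

Up to corner terms, $\partial_ng+w$ is the sum of three functions:

- $\cosh s$ times the test function defining $H_R$;
- $\sinh s$ times the left wall function of lemma 5.1(iii), with $T=2R-O(1)$;
- $-\sinh s$ times the right wall function, with $T=2R+R\tanh s-O(1)$.

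All three are supported in $t'<0$, where $\Phi^g_{\rm ret}=\Phi^b_{\rm ret}$. Write $P_n=H\cosh s+P_y\sinh s$. By (5.2), $|\langle P_y\rangle|\le\langle H\rangle=O(R)$. Lemma 5.1 gives
$$\begin{aligned}\langle Q\rangle&=\mu R\cosh s+\big(\langle P_y\rangle-\mu R\tanh s\big)\sinh s+o(R+\mathcal E)\\&=\mu R'+\langle P_y\rangle\sinh s+o(R+\mathcal E).\end{aligned}$$
By (5.4), $\mathcal E\le2\langle Q\rangle+O(R)$, so $\mathcal E=O(R)$. The lower bound on $Q$, applied for $s=\pm1$, now forces $\langle P_y\rangle=o(R)$. This proves the second assertion. The last follows from (5.4). ∎

Let $A\in\mathcal M(O)$ with $\overline O\subset\{t<0\}$. Choose a test function $G$ equal to $\lambda(1-\theta(t/\ell))$ near the causal future of $\overline O$. The operator
$$A^{\rm out}=S(G)A^GS(G)^*$$
does not depend on this choice.

**Lemma 5.3.** *Suppose that $A^{\rm out}$ is weakly localized in $O_{r\ell}$ and $\pm A^{\rm out}\le a+a'\ell H$. Then for all $s$,*
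$$|\omega(\Lambda_sA)|\le a+Ca'\big(r^{-1}+r\ell^{\kappa/2}\big),$$
*where $C$ is independent of $s$, $r$, $\ell$ and $A$.*

*Proof.* Compute (5.3) along the line $t'=0$. This expresses $\omega(\Lambda_sA)$ as the average, in the vector $S(g)\psi_R$, of the boosted $A^{\rm out}$ over a segment of length $R'$. Apply lemma 1.1(a) and (1.4) at scale $\ell$. The average is at most
$$a+Ca'\big(r^{-1}+r\ell^2\mathcal E/R'\big)+o(1).$$
Now use lemma 5.2. ∎

### 5.4 Main result

#### Positivity of the energy

Let $A$ be a local element whose orbit under translations along $n$ is norm differentiable, with derivative $\dot A$. For small $\eta$ put
$$B_1=\eta A,\qquad B_0=(1-\eta^2A^*A)^{1/2},\qquad Z=-i\sum_jB_j^*\dot B_j.$$
Place copies of the $B_j$ below the line $t'=0$, away from the walls, with a fixed spacing large enough for them to commute. As in [BKR78], compose the corresponding maps $X\mapsto\sum_jB_j^*XB_j$.

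By (5.1), the composition sends $Q$ to $Q$ plus the sum of the copies of $Z$. The result is still at least $\inf\operatorname{spec}Q$. By lemma 5.2, the sum of the copies has expectation at least $-o(R)$. Averaging over the position of the array gives $\omega(Z)\ge0$. Now
$$Z=-i\eta^2\Big(A^*\dot A-\tfrac12(A^*A)^{\cdot}\Big)+O(\eta^4),$$
and $\omega$ is translation invariant. Hence, for every future timelike $n$,
$$-i\,\omega(A^*\dot A)\ge0.\tag{5.5}$$

#### Continuity

Let $A\in\mathfrak A$, and let $Y=\gamma A-A$ for a Poincaré transformation $\gamma$ near the identity. After a translation, $Y$ is localized in $t<0$. By theorem 4.4(b), $Y^{\rm out}$ is bounded on $\mathcal H^{1/2}$, and is $O(|\gamma|)$ from $\mathcal H^{1/2}$ to $\mathcal H^{-1/2}$. So $(Y^*Y)^{\rm out}\le C|\gamma|(1+H)$. Lemma 5.3, with $\ell$ and $r$ fixed, gives
$$\omega(\Lambda_s(Y^*Y))\le C|\gamma|\qquad\text{uniformly in }s.\tag{5.6}$$
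The same argument applies when $Y$ is the difference between the weak integral $A_\chi=\int\chi(p)\tau_pA\,dp$ and a Riemann sum, with the mesh in place of $|\gamma|$.

#### The short distance limit

Put
$$\epsilon=\exp(-|\log\ell|^{1/2}),\qquad\Phi_\ell(f)=i\epsilon^{-1}\big(S_\lambda(\epsilon\,\delta_\ell f)-1\big).$$
This is a bounded approximation to the interacting field at scale $\ell$. Let $f_1,\dots,f_n$ be supported in mutually spacelike diamonds, which we may take to lie in $t<0$. Put $A=\Phi(f_1)\cdots\Phi(f_n)$ and $A_0=\langle\Omega,A\Omega\rangle$.

By corollary 2.3, $\zeta^{\sum h_j}G(\zeta u)$ is a bounded holomorphic function of $\zeta^{1/q}$ near $0$. With (I2), this gives a module map $\Theta$ such that
$$\|e^{-\rho H}(A-\Theta)e^{-\rho H}\|\le C\rho^{-1/q}\qquad(\rho\ge1).\tag{5.7}$$
The map $\Theta$ is the limit of the contracted operators $\delta_\zeta(A)$, so it commutes with the fields spacelike to the origin. Being translation invariant, it commutes with all the fields. Since $\Theta\Omega=A_0\Omega$, the minimality of $\mathcal F$ gives $\Theta=A_0$.

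Let $B$ be the operator $(\Phi_\ell(f_1)\cdots\Phi_\ell(f_n))^{\rm out}$, rescaled to $\ell=1$. Then $\|B\|\le C\epsilon^{-n}$. Before rescaling, (3.3) expresses it as
$$(i/\epsilon)^n\sum_{J\subset\{1,\dots,n\}}(-1)^{n-|J|}\,S\Big(G+\epsilon\sum_{j\in J}\delta_\ell f_j\Big)S(G)^*.$$
At scale $\ell$, the function $G$ has size $\ell^\kappa$ and the other couplings have size $\epsilon^{1/2}$. Apply theorem 4.4(c) with $N>2n$. The terms involving $G$ tend to zero, because $\ell^\kappa$ is smaller than every power of $\epsilon$. Of the other terms, those of degree less than $n$ cancel, and degree $n$ gives $A$. Higher degrees are $O(\epsilon|\log\ell|^C)$. So $B-A\to0$ in norm on the spectral subspace $H\le1$.

Split a unit vector $\psi$ at $H=\epsilon$, and use (5.7) with $\rho=1/\epsilon$ on the lower part. The upper part has norm at most $(\langle\psi,H\psi\rangle/\epsilon)^{1/2}$. Thus
$$|\langle\psi,(B-A_0)\psi\rangle|\le o(1)+C\epsilon^{-2n-2}\langle\psi,H\psi\rangle.$$
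Apply lemma 5.3 to the real and imaginary parts, with $r=\ell^{-\kappa/4}$. Since $\epsilon^{-2n-2}\ell^{\kappa/4}\to0$,
$$\omega\big(\Lambda_s(\Phi_\ell(f_1)\cdots\Phi_\ell(f_n))\big)\longrightarrow A_0\qquad(\ell\to0),\tag{5.8}$$
uniformly in $s$.

#### Averaging over boosts

Let $\omega_\lambda(X)$ be an invariant mean of the function $s\mapsto\omega(\Lambda_sX)$. This state is Poincaré invariant, and it inherits (5.5), (5.6) and (5.8).

By (5.6), the Poincaré group acts strongly continuously on the GNS space of $\mathfrak A$. The Riemann sums for $A_\chi$ converge in the GNS norm. So (5.5), applied to all $A_\chi$, says that $P_n\ge0$ on this space. We have proved our main theorem.

**Theorem 5.4.** *Let $\Phi_a$ be relevant scalar primary fields of a unitary rational CFT as in section 1.3, and let $\lambda_a$ be any real numbers. There is a Poincaré invariant state $\omega_\lambda$ on $\mathfrak A$ whose GNS representation $\pi$ has the following properties.*

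*(a) The von Neumann algebras $\{\pi(S_\lambda(f)):\operatorname{supp}f\subset O\}''$ form a local net. It is covariant under a strongly continuous unitary representation of the proper orthochronous Poincaré group, which fixes the cyclic vector.*

*(b) The energy-momentum spectrum lies in the closed forward light cone.*

*(c) For real $f_1,\dots,f_n$ supported in mutually spacelike diamonds,*
$$\lim_{\ell\to0}\omega_\lambda\big(\Phi_\ell(f_1)\cdots\Phi_\ell(f_n)\big)=\langle\Omega,\Phi(f_1)\cdots\Phi(f_n)\Omega\rangle.$$

By analyticity, the numbers in (c) determine all Wightman functions of the conformal fields $\Phi_a$.

## 6 Concluding remarks

Theorems 4.4 and 5.4 need no restriction on the dimensions within $(0,2)$, on the size of the couplings, or on logarithmic resonances between counterterms. Rationality and complete unitarity enter only through (I1)–(I3).

Several questions remain. We do not prove that the vacuum vector is unique, that $\omega_\lambda$ is normal on $\mathcal M(O)$, or that there are unbounded Wightman fields in the vacuum representation. We do not identify the infrared behaviour, which is expected to be massive in some examples and conformal in others. Marginal perturbations are not covered, since proposition 4.3 needs $\kappa>0$.

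## References

[BF00] R. Brunetti, K. Fredenhagen, Microlocal analysis and interacting quantum field theories. Commun. Math. Phys. 208 (2000).

[BFR21] D. Bahns, K. Fredenhagen, K. Rejzner, Local nets of von Neumann algebras in the sine-Gordon model. Commun. Math. Phys. 383 (2021). arXiv:1712.02844.

[BKR78] O. Bratteli, A. Kishimoto, D. Robinson, Ground states of quantum spin systems. Commun. Math. Phys. 64 (1978).

[BW24] R. Bauerschmidt, C. Webb, The Coleman correspondence at the free fermion point. J. Eur. Math. Soc. 26 (2024).

[CF94] F. Constantinescu, R. Flume, The convergence of strongly relevant perturbations in 2D conformal field theories. Phys. Lett. B 326 (1994).

[CGN16] F. Camia, C. Garban, C. Newman, Planar Ising magnetization field II. Ann. Inst. H. Poincaré Probab. Statist. 52 (2016).

[CKLW18] S. Carpi, Y. Kawahigashi, R. Longo, M. Weiner, From vertex operator algebras to conformal nets and back. Mem. Amer. Math. Soc. 254 (2018).

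[CTW22] S. Carpi, Y. Tanimoto, M. Weiner, Local energy bounds and strong locality in chiral CFT. Commun. Math. Phys. 390 (2022). arXiv:2103.16475.

[DH00] J. Dimock, T. Hurd, Sine-Gordon revisited. Ann. Henri Poincaré 1 (2000).

[EG73] H. Epstein, V. Glaser, The role of locality in perturbation theory. Ann. Inst. H. Poincaré A 19 (1973).

[FH05] C. Fewster, S. Hollands, Quantum energy inequalities in two-dimensional conformal field theory. Rev. Math. Phys. 17 (2005).

[FL14] K. Fredenhagen, F. Lindner, Construction of KMS states in perturbative QFT and renormalized Hamiltonian dynamics. Commun. Math. Phys. 332 (2014).

[FP77] J. Fröhlich, Y.M. Park, Remarks on exponential interactions and the quantum sine-Gordon equation in two space-time dimensions. Helv. Phys. Acta 50 (1977).

[Gli68] J. Glimm, Boson fields with the $:\!\Phi^4\!:$ interaction in three dimensions. Commun. Math. Phys. 10 (1968).

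[Gui18] B. Gui, Energy bounds condition for intertwining operators of type $B$, $C$, and $G_2$ unitary affine vertex operator algebras. arXiv:1809.07003.

[Gui19a] B. Gui, Unitarity of the modular tensor categories associated to unitary vertex operator algebras, I. Commun. Math. Phys. 366 (2019).

[Gui19b] B. Gui, Unitarity of the modular tensor categories associated to unitary vertex operator algebras, II. Commun. Math. Phys. 372 (2019). arXiv:1712.04931.

[GW93] S. Głazek, K. Wilson, Renormalization of Hamiltonians. Phys. Rev. D 48 (1993).

[HK07] Y.-Z. Huang, L. Kong, Full field algebras. Commun. Math. Phys. 272 (2007).

[Hua05] Y.-Z. Huang, Differential equations and intertwining operators. Commun. Contemp. Math. 7 (2005).

[JT23] C. Jäkel, Y. Tanimoto, Towards integrable perturbation of 2d CFT on de Sitter space. arXiv:2301.12468.

[Kis64] J. Kisyński, Sur les opérateurs de Green des problèmes de Cauchy abstraits. Studia Math. 23 (1964).

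[OAI26] OpenAI, Strongly rational unitary vertex operator algebras and conformal nets. Preprint, github.com/openai/math (2026).

[Spe69] E. Speer, Generalized Feynman Amplitudes. Princeton University Press (1969).

[Ten24] J. Tener, Fusion and positivity in chiral conformal field theory. Geom. Funct. Anal. 34 (2024).

[TL04] V. Toledano-Laredo, Fusion of positive energy representations of LSpin(2n). arXiv:math/0409044.

[Vid07] G. Vidal, Entanglement renormalization. Phys. Rev. Lett. 99 (2007).

[Was98] A. Wassermann, Operator algebras and conformal field theory III. Invent. Math. 133 (1998).

[Zam87] A.B. Zamolodchikov, Renormalization group and perturbation theory near fixed points in two-dimensional field theory. Sov. J. Nucl. Phys. 46 (1987).

[Zam89] A.B. Zamolodchikov, Integrable field theory from conformal field theory. Adv. Stud. Pure Math. 19 (1989).
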